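\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{mainthm}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{cln}{Claim}

\newcommand{\mC}{{\mathbb C}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dv}{\operatorname{div}}

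\numberwithin{equation}{section}

\begin{document}
\title{Which normal surface singularities are semistable?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13H15; Secondary 13B22, 14J17, 14L24}

\begin{abstract}
Mumford \cite{Mu} defined semistability of local rings by an inequality between multiplicities and colengths, which holds at every point of an asymptotically Chow semistable variety, and he began the classification in dimension two. We complete it for normal surface singularities, in every characteristic. The semistable ones are exactly the log canonical singularities of multiplicity at most six, except for those of multiplicity six whose dual graph has the shape $\widetilde{D}$. In particular, we prove the conjecture of Ma and Smirnov that simple elliptic hypersurface singularities are semistable.
\end{abstract}

\maketitle

\section*{Introduction}
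Lech \cite{Le} showed that the multiplicity of an ideal in a local ring is bounded by a constant times its colength. Mumford \cite{Mu} discovered that the best constant controls the singularities which occur in geometric invariant theory. He called a $d$-dimensional local ring $A$ semistable if
$$e(I) \le (d+1)!\ \ell(A[[t]]/I)$$
for every ideal $I \subset A[[t]]$ of finite colength, and proved that the local rings of an asymptotically Chow semistable projective variety are semistable. For reduced curves, this condition leaves only smooth points and nodes.

The classification in dimension two was begun by Mumford and continued by Shah \cite{Sh}. They obtained necessary conditions and lists of candidates, but did not decide in general which candidates are semistable. The difficulty is that one ideal suffices to exclude a singularity, while semistability is a statement about all ideals of a three-dimensional ring. Ma and Smirnov \cite{MS} recently proved that semistable normal surface singularities are log canonical. They also established semistability of rational double points, certain rational triple points, Mumford's polygonal cones, cones over rational normal curves of degree at most six, and the semi-log canonical hypersurfaces which are not simple elliptic. Their method is degeneration to the monomial case. They conjectured that simple elliptic hypersurfaces are semistable too, and asked whether this holds for all log canonical singularities of multiplicity at most $d+1$ (see \cite[Section 7.5]{MS}; for cones over elliptic curves, semistability was asserted without proof in \cite{Mu}). For later work on the best constant in Lech's inequality, see \cite{CL}.

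In this paper we solve the classification problem for normal surfaces. We say that a singularity is of type $\widetilde{D}$ if the exceptional divisor of its minimal resolution is a chain of smooth rational curves with two $(-2)$-curves attached at each end. Over $\mC$, these are the rational singularities which arise as quotients of cusps and simple elliptic singularities by involutions with an isolated fixed point.

\renewcommand{\themainthm}{6.1}
\begin{mainthm}
Let $A$ be a two-dimensional excellent normal local ring with algebraically closed residue field. Then $A$ is semistable if and only if $A$ is log canonical and either $e(A) \le 5$, or $e(A)=6$ and $A$ is not of type $\widetilde{D}$.
\end{mainthm}

The new part is sufficiency. Necessity follows from \cite{MS} and two test ideals of the kind used in \cite{Mu} and \cite{Sh}, and we claim no novelty for it.

Like Takagi and Watanabe \cite{TW}, we work with anti-nef cycles. They proved the subadditivity of multiplier ideals on log terminal surfaces, in any characteristic, by translating it into an inequality for anti-nef cycles and controlling the corrections made by the anti-nef closure. We use anti-nef cycles and their closures to pass from $A$ to a semigroup ring or to the section ring of a curve. There the multiplicity is a sum of volumes, which we estimate by triangulations as in \cite{Mu} and \cite{KSZ}. The main case is that of star-shaped graphs. Here the corrections made by the anti-nef closure destroy the convexity on which the toric estimate depends (Remark \ref{explain}). We restore it by a superadditivity property of multiplicities, and show that base points compensate for the resulting error.

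\section{Semistable local rings}
\begin{notation}
In what follows, $(A,\m)$ is a two-dimensional excellent normal local ring with algebraically closed residue field $\Bbbk$. It need not contain a field. All the properties under discussion are unchanged by completion, so we assume that $A$ is complete. We denote by $X \to \Spec A$ the minimal resolution, by $E$ its reduced exceptional divisor and by $K$ a canonical divisor of $X$. Cycles are supported on $E$. For $y \in \mR$, put $y^+=\max(y,0)$ and $y^-=\max(-y,0)$.
\end{notation}

\begin{defn}
The ring $A$ is \textit{semistable} if $e(I) \le 6\,\ell(A[[t]]/I)$ for every ideal $I \subset A[[t]]$ of finite colength. A two-dimensional finitely generated graded algebra $G=\bigoplus_{n \ge 0}G_n$ with $G_0=\Bbbk$ is \textit{homogeneously semistable} if $e(I) \le 6\,\ell(G[t]/I)$ for every ideal of finite colength of the form $I=\bigoplus_{n,s} I_{n,s}t^s$ with $I_{n,s} \subseteq G_n$. We call such ideals \textit{homogeneous}.
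\end{defn}

The following degeneration argument is standard (cf. \cite{Mu}, \cite{MS}).

\begin{prop}\label{degen}
Let $A=F_0 \supset \m=F_1 \supseteq F_2 \supseteq \cdots$ be a multiplicative filtration by ideals of finite colength with $\bigcap F_n=0$. If $G=\bigoplus F_n/F_{n+1}$ is homogeneously semistable, then $A$ is semistable.
\end{prop}
\begin{proof}
For $I \subset A[[t]]$ of finite colength, put $I_s=\{g \in A \mid gt^s \in I+(t^{s+1})\}$ and $\mathrm{in}(I)=\bigoplus_s \mathrm{gr}(I_s)t^s \subset G[t]$. By Chevalley's lemma $I_0$ contains some $F_n$, so $I$ and $\mathrm{in}(I)$ have the same colength. Since $\mathrm{in}(I)^k \subseteq \mathrm{in}(I^k)$ for all $k$, we have $e(I) \le e(\mathrm{in}(I))$.
\end{proof}

We need three known results.

\begin{thm}[\cite{MS}]\label{MS}
If $A$ is semistable, then $A$ is log canonical. If $A$ is regular or a rational double point, then $A$ is semistable.
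\end{thm}

\begin{thm}[{see \cite[Section 3.3]{Ko}}]\label{list}
If $A$ is log canonical and not regular, then one of the following holds.
\begin{enumerate}
\item[(a)] $E$ is a smooth curve of genus one, a rational curve with one node, or a cycle of smooth rational curves.
\item[(b)] $E$ is a chain $E_1,\dots,E_r$ with $c \in \{0,1,2\}$ forks, and $r \ge 2$ if $c \ge 1$. Here a fork is a pair of $(-2)$-curves attached to an end of the chain, and two forks lie at different ends.
\item[(c)] $E$ is star-shaped, and the determinants of its branches are $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$ or $(2,2,2,2)$.
\end{enumerate}
In cases \textup{(b)} and \textup{(c)}, $A$ is a rational singularity and $E$ is a tree of smooth rational curves meeting transversally.
\end{thm}

Type $\widetilde{D}$ consists of case (b) with $c=2$ and of the case $(2,2,2,2)$, in which the chain has length one.

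A cycle $Z$ is \textit{anti-nef} if $Z \cdot C \le 0$ for every component $C$ of $E$. The \textit{anti-nef closure} of a cycle is the smallest anti-nef cycle dominating it. The anti-nef closure of $E$ is the fundamental cycle $Z_f$.

\begin{thm}[\cite{Ar}, \cite{Li}]\label{anti-nef}
Let $A$ be a rational singularity which is not regular, and let $Z \neq 0$ be an anti-nef cycle. Then $\cO_X(-Z)$ is generated by the ideal $\mathfrak{a}_Z=H^0(X,\cO_X(-Z))$, and
$$e(\mathfrak{a}_Z)=-Z^2, \qquad \ell(A/\mathfrak{a}_Z)=-\tfrac12(Z^2+K\cdot Z).$$
Moreover $\mathfrak{a}_{Z_f}=\m$.
\end{thm}

\begin{rem}\label{lift}
$(1)$ It follows that $e(A)=2+K \cdot Z_f \ge 2+K\cdot E$, because $K$ is nef.

$(2)$ For each component $C$ of $E$, every section of $\cO_C(-Z)$ lifts to $\mathfrak{a}_Z$. Indeed $H^1(X,\cO_X(-C))=0$, and $\cO_X(-Z-C)$ is a quotient of a direct sum of copies of $\cO_X(-C)$. Hence $H^1(X,\cO_X(-Z-C))=0$.
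\end{rem}

\section{Homogeneous ideals}
In this section, $C$ is a smooth connected projective curve over $\Bbbk$, $D$ is a $\mQ$-divisor on $C$ of degree $\delta>0$, and $G_n=H^0(C,\cO_C(\lfloor nD \rfloor))$.

For $P \in C$ and $0 \ne g \in G_n$, let $\ord_P g$ be the coefficient of $P$ in $\dv g+nD$. Thus $\sum_P \ord_P g=n\delta$. Let $\nu_P(n)$ be the fractional part of the coefficient of $P$ in $nD$. When $P$ is understood, we write
$$[n,j]=(n,\nu_P(n)+j) \qquad (n,j \in \mZ_{\ge 0}).$$
These are the points in the quadrant $\Omega=\{(m,z) \in \mR_{\ge 0}^2\}$ of a lattice of covolume one. Those with a given $n$ form the \textit{column} $n$, which contains $(n,\ord_Pg)$.

Let $I \subset G[t]$ be a homogeneous ideal of finite colength. Its \textit{Newton polyhedron at $P$} is
$$\mathrm{conv}\{(n,\ord_Pg,s) \mid 0 \ne g \in I_{n,s}\}+\mR_{\ge 0}^3.$$
It can be computed from finitely many generators of $I$. It is the epigraph of a convex function $r_P:\Omega \to \mR_{\ge 0}$ which is nonincreasing in both variables. If $G_n \ne 0$, put
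$$\rho_n=\min\{s \mid I_{n,s} \ne 0\}.$$
The function $\check\rho(m)=\min_z r_P(m,z)$ does not depend on $P$. It is the largest convex function with $\check\rho(n) \le \rho_n$ whenever $G_n \ne 0$. Note that $r_P \le r_P(0,z)=\rho_0$, and that $r_P(m,z)=\check\rho(m)$ for all but finitely many $P$. We regard functions of $m$ also as functions on $\Omega$.

The next proposition belongs to the theory of torus actions of complexity one (cf. \cite{AH}, \cite{La}). We include a proof.

\begin{prop}\label{volume}
\textup{(i)} Let $0 \ne g \in G_n$. Then $gt^s$ lies in the integral closure $\overline{I^k}$ if and only if $k\,r_P(n/k,(\ord_Pg)/k) \le s$ for all $P$.

\textup{(ii)} If $\rho \ge \check\rho$ is a continuous function with compact support on $\mR_{\ge 0}$, then
$$e(I) \le 6\delta\int_0^\infty m\rho(m)\,dm+6\sum_P\int_\Omega (r_P-\rho)^+.$$
Equality holds if $\rho=\check\rho$.
\end{prop}
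\begin{proof}
(i) The Rees algebra $G[t][Iu]$ is generated by finitely many terms $g\chi^nt^su^k$ with $g \in \Bbbk(C)$, where $\chi$ records the degree in $G$. A term is integral over it if and only if every discrete valuation over $\Bbbk$ which is nonnegative on these generators is nonnegative on that term. On terms, a valuation is given by a linear form in $(n,\ord_Pg,s,k)$, for some $P$, whose second coefficient is nonnegative. Conversely, every rational form of this kind comes from a valuation. The assertion follows from the duality of polyhedral cones.

(ii) For $s \ge \check\rho(m)$, put $\beta_P(m,s)=\min\{z \mid r_P(m,z) \le s\}$ and $\beta=\sum_P\beta_P$. Taking convex combinations of generators of $I$, we see that $\beta(m,s) \le m\delta$. For $0 \le s<\check\rho(m)$, put $\beta(m,s)=m\delta$. By (i) and the Riemann--Roch theorem, the part of $G[t]/\overline{I^k}$ of degree $(n,s)$ has dimension $k\beta(n/k,s/k)+O(1)$, and it vanishes when $(n/k,s/k)$ lies outside a fixed bounded set. Hence $e(I)=6\iint \beta\,dm\,ds$. Now use the bound $\beta \le m\delta$ for $s<\rho(m)$, and the identity
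\begin{equation*}
\int_{\rho(m)}^\infty\beta_P(m,s)\,ds=\int_0^\infty(r_P(m,z)-\rho(m))^+\,dz. \qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{super}
Let $\varphi:\mZ_{\ge 0} \to \mZ_{\ge 0}$ be nonincreasing and eventually zero. Put
$$I^\varphi=\bigoplus_{n,s \ge 0} I_{n,s}t^{s+\varphi(n)}, \qquad J^\varphi=\bigoplus_{n,s \ge 0} G_nt^{s+\varphi(n)}.$$
Then $e(I^\varphi) \ge e(I)+e(J^\varphi)$.
\end{lem}
\begin{proof}
This is the concavity of the Chow weight. Let $Y=\Proj G[u]$ with $\deg u=1$. For large and divisible $N$, embed $Y$ by $\bigoplus_{n \le N}G_n$. Choose a homogeneous basis $\{g_\alpha\}$ of this space which is compatible with the flags $(I_{n,s})_s$. Let $w_\alpha$ be the least $s$ with $g_\alpha t^s \in I$, and put $\varphi_\alpha=\varphi(\deg g_\alpha)$. The three ideals $I$, $J^\varphi$, $I^\varphi$ have the form $I(c)=(g_\alpha t^{c_\alpha})_\alpha$ with $c=w$, $\varphi$, $w+\varphi$ respectively. In each case $c_\alpha=0$ for $g_\alpha \in G_N$.

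Let $\mathrm{Ch}(u_{i\alpha})$, where $i=1,2,3$, be the Chow form of $Y$. For general $u_{i\alpha} \in \Bbbk$, the order in $t$ of $\mathrm{Ch}(t^{c_\alpha}u_{i\alpha})$ is the intersection number over $t=0$ of the three divisors $\sum_\alpha u_{i\alpha}t^{c_\alpha}g_\alpha=0$ on $Y \times \mathbb{A}^1$. Over $t=0$ they can meet only at the vertex of $\Spec G$, since $G_N$ has no other common zero on $Y$. There their equations generate a reduction of $I(c)$. Hence this order is $e(I(c))$, as in \cite[Section 2]{Mu}. It is the minimum of finitely many linear functions of $c$, one for each monomial of $\mathrm{Ch}$, and so it is superadditive.
\end{proof}

We estimate the integrals by triangulations. Let $T$ be a triangulation of a plane region by lattice triangles. The \textit{load} $w(v)$ of a vertex $v$ is twice the total area of the triangles at $v$. If $T$ is unimodular, this is the number of triangles at $v$. For a function $y$ on the vertices, let $y^T$ be its piecewise linear extension. If $y$ has finite support, then
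\begin{equation}\label{load}
6\int y^T=\sum_v w(v)y(v).
\end{equation}
The region of $\Omega$ above a segment joining lattice points in two adjacent columns is called a \textit{half-strip}. It is a union of unimodular parallelograms, and there are two ways to triangulate it by parallel diagonals. In either one, one corner has load $1$, the other corner has load $2$, and all other vertices have load $3$. We say that the triangulation \textit{favors} the column of the corner with load $1$.

\section{Elliptic case}
\begin{prop}\label{elliptic}
If $A$ is as in Theorem \ref{list} \textup{(a)} and $e(A) \le 6$, then $A$ is semistable.
\end{prop}
\begin{proof}
The cycle $E$ is anti-nef, so $L=\cO_E(-E)$ is nef, of degree $d=-E^2>0$. Since $\omega_E \cong \cO_E$, we have $H^1(E,L^n)=0$ for $n \ge 1$, and hence $H^1(X,\cO_X(-nE))=0$ for $n \ge 1$. The filtration $F_n=H^0(X,\cO_X(-nE))$ therefore has the graded ring $G=\bigoplus H^0(E,L^n)$, with $\dim G_n=nd$ for $n \ge 1$. From $\m^n \subseteq F_n$ we get $d \le e(A) \le 6$. Contracting the components of $E$ on which $L$ is trivial does not change $G$, so we may assume that $L$ is ample.

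Let $C_i$ be the normalizations of the components of $E$, let $d_i=\deg L|_{C_i}$, and let $G^i$ be the section ring of $L|_{C_i}$. For a homogeneous ideal $I \subset G[t]$, the associativity formula gives $e(I)=\sum_i e(IG^i[t])$. Let $\rho_{i,n}$ be the least $s$ with $I_{n,s}|_{C_i} \ne 0$, so that $\rho_{i,0}=\rho_0$ is independent of $i$. For $P \in C_i$ put $x_P[n,j]=(r_P[n,j]-\rho_{i,n})^+$. Apply Proposition \ref{volume} to the linear interpolation of the $\rho_{i,n}$, and triangulate $\Omega$ by half-strips favoring the left. By the convexity of $r_P$ and \eqref{load}, we obtain $e(I) \le d\rho_0+\sum_{n \ge 1}e_n$, where
$$e_n=6n\sum_i d_i\rho_{i,n}+\sum_P\Bigl(3x_P[n,0]+6\sum_{j \ge 1}x_P[n,j]\Bigr).$$
On the other hand, $\ell(G[t]/I)=\rho_0+\sum_{n \ge 1}\ell_n$ with $\ell_n=\sum_s\codim I_{n,s}$.

If $n=d=1$, then $G_1$ is spanned by a section with a single simple zero, so $e_1 \le 6\ell_1+3\rho_0$. In this case $d+3 \le 6$. Thus it suffices to prove $e_n \le 6\ell_n$ when $nd \ge 2$.

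Put $V=I_{n,s}$, and let $B_s$ be the base divisor of $V$ on the union of those $C_i$ on which $V$ does not vanish. Then $x_P[n,j]$ is at most the number of $s \ge \rho_{i,n}$ with $\mathrm{mult}_PB_s>j$. Hence $e_n \le \sum_s \varepsilon_s$, where
$$\varepsilon_s=6n\sum_{V|_{C_i}=0}d_i+6\deg B_s-3\,\#\Supp B_s.$$
If $V=0$, then $\varepsilon_s=6\codim V$. Assume that $V \ne 0$.

Suppose that some node of $E$ is a base point of $V$. Delete the components on which $V$ vanishes, and separate the branches at the remaining nodes which are base points. We get $k \ge 1$ chains of smooth rational curves, and $B_s$ contains the two end points of each chain. On these chains $L^n(-B_s)$ is nef, of total degree $d'$, say. Therefore $\dim V \le d'+k$, and $\varepsilon_s \le 6(nd-d')-6k \le 6\codim V$.

Suppose that no node is a base point. Then $L^n(-B_s)$ is nef on $E$. If $\deg B_s<nd$, then $\codim V \ge \deg B_s$. If $\deg B_s=nd$, then $\codim V=nd-1$. Thus $\varepsilon_s \le 6\codim V$, unless $B_s=ndP$ for a single point $P$, in which case $\varepsilon_s=6\codim V+3$.

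If this exception occurs, then $E$ is irreducible, and it occurs precisely for $\rho_{1,n} \le s<s'$, where $s'$ is the least index with $\dim I_{n,s'} \ge 2$. Since $h^0(E,\cO_E(P))=1$, the space $I_{n,s'}$ contains a section of order at most $nd-2$ at $P$. By convexity, $x_P[n,nd-1] \le \frac12(s'-\rho_{1,n})$, whereas we used the bound $s'-\rho_{1,n}$ above. This term has coefficient $6$ in $e_n$, so we recover $3$ for each exceptional $s$. Hence $e_n \le 6\ell_n$, and Proposition \ref{degen} applies.
\end{proof}

\section{Chains with forks}
\begin{prop}\label{chain}
Let $A$ be as in Theorem \ref{list} \textup{(b)}, and put $d=K\cdot E$. If $c \le 1$ and $d \le 4$, or if $c=2$ and $d \le 3$, then $A$ is semistable.
\end{prop}
\begin{proof}
Put $b_i=-E_i^2$, so that $d=\sum(b_i-2)$. Let
$$M=\{(a_0,\dots,a_{r+1}) \in \mZ^{r+2} \mid a_{i-1}+a_{i+1}=b_ia_i \text{ for } 1 \le i \le r\},$$
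which we identify with $\mZ^2$ by $(a_1,a_2)$. Put $\lambda=a_0-a_1$ if there is a fork at $E_1$, and $\lambda=a_0$ otherwise. Similarly put $\lambda'=a_{r+1}-a_r$ or $\lambda'=a_{r+1}$ at the other end. Let $\sigma=\{\lambda \ge 0,\ \lambda' \ge 0\} \subset M_\mR$.

For $0 \ne a \in \sigma$, extend $\sum_{i=1}^r a_iE_i$ by giving the curves of the forks the coefficients $a_0/2$ and $a_{r+1}/2$ respectively. The result is a nonzero real anti-nef cycle, so $a_1,\dots,a_r>0$. In particular $\sigma$ is strictly convex and two-dimensional. Let $\Gamma$ be obtained from $\sigma \cap M$ by removing the odd multiples of the primitive vector on each boundary ray which belongs to a fork.

Let $P=E_1 \cap E_2$, or any point of $E_1$ if $r=1$. Let $v$ be the rank two valuation of the flag $P \in E_1$. Thus $v(g)=(a_1,a_2)$, where $a_1$ is the order of $g$ along $E_1$ and $a_2$ is the intersection number of $\dv g-a_1E_1$ with $E_1$ at $P$.

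\begin{cln}
$\Gamma \subseteq v(A \setminus 0) \subseteq \sigma \cap M$.
\end{cln}
\begin{proof}[Proof of Claim $1$]
Let $a \in \Gamma$. We round the above cycle by giving the curves of a fork at $E_1$ the coefficients $\lfloor a_0/2 \rfloor$ and $\lceil a_0/2 \rceil$, and likewise at $E_r$. The resulting cycle $Z$ is still anti-nef, because $2\lfloor a_0/2 \rfloor<a_1$ only if $a_0=a_1$ is odd. If $r \ge 2$, take a section of $\cO_{E_1}(-Z)$ which does not vanish at $P$. If $r=1$, take one which vanishes to order exactly $a_2$. By Remark \ref{lift}, it lifts to an element $g \in A$, and $v(g)=a$.

Conversely, let $a=v(g)$, and let $z_i$ be the order of $g$ along $E_i$. Let $z_0$ be the sum of its orders along the curves of the fork at $E_1$, or zero if there is none, and define $z_{r+1}$ likewise. The exceptional part of $\dv g$ is anti-nef, so $\lambda$ and $\lambda'$ are nonnegative on $(z_i)$. From $\dv g\cdot E_1=0$ we get $a_0 \ge z_0$. Since $a_1=z_1$, this gives $\lambda(a) \ge 0$. The differences $y_i=a_i-z_i$ satisfy $y_1=0$, $y_2 \ge 0$ and $y_{i+1} \ge b_iy_i-y_{i-1}$ for $2 \le i \le r$. Hence $y_{r+1} \ge y_r \ge 0$, and $\lambda'(a) \ge 0$.
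\end{proof}

\begin{cln}
The cone $\sigma$ can be subdivided into $n=d+2-c$ unimodular cones.
\end{cln}
\begin{proof}[Proof of Claim $2$]
The forms $\lambda,a_1,\dots,a_r,\lambda'$ define a unimodular subdivision of the dual cone. The corresponding toric resolution has self-intersection numbers $-b_i'$, where $b_i'=b_i-1$ at a fork and $b_i'=b_i$ otherwise. Thus $n=2+\sum(b_i'-2)$. This expression is unchanged when we contract a $(-1)$-curve at an end of a chain of length at least two. By such contractions we reach either a single $(-1)$-curve or a minimal resolution. In the first case $\sigma$ is unimodular and $n=1$. In the second, the Hilbert basis of $\sigma \cap M$ has $n+1$ elements \cite{Ri}, and consecutive ones form bases of $M$.
\end{proof}

As in Proposition \ref{degen}, we may replace an ideal of $A[[t]]$ by its initial ideal with respect to $t$ and $v$. This is a monomial ideal $I$ in the polynomial ring over the semigroup ring of $v(A\setminus 0)$. Its Newton polyhedron is the epigraph of a convex function $\psi \ge 0$ on $\sigma$. By Claim 1, $e(I)=6\int_\sigma \psi$ and the colength of $I$ is at least $\sum_{a \in \Gamma}\psi(a)$.

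Let $u_0,\dots,u_n$ be the primitive vectors of the subdivision in Claim 2. On the $l$-th cone, write $(i,j)$ for $iu_{l-1}+ju_l$. Its standard triangulation is cut out by the lines on which $i$, $j$ or $i+j$ is an integer. If we use it on every cone, the loads are $n$ at the origin, $3$ at the other boundary points of $\sigma$, and $6$ in the interior. By \eqref{load}, this settles the case $c=0$, where $n \le 6$.

If $c=2$, bound $\psi$ at each odd boundary point by the mean of its values at the two neighbors on the same ray. The coefficient of $\psi(0)$ becomes $n+3 \le 6$, and that of every other point of $\Gamma$ becomes $6$. This settles the case $c=2$.

Suppose that $c=1$, so that $n \le 5$, and that $u_0$ belongs to the fork. In each cone we change the triangulation on $0 \le j \le 1$ only. In the first cone, take the triangles with vertices $(2k,0)$, $(2k+2,0)$, $(c_k,1)$ for $k \ge 0$, and fill the spaces between them with unimodular triangles. We do this once with $c_k=2k$ and once with $c_k=(2k-1)^+$, and average the two estimates. The averaged loads from this cone are $2$ at the origin, at most $6$ at $(2k,0)$, zero at $(2k+1,0)$, $4$ at $u_1$, and the standard ones elsewhere. In each of the other cones, keep the triangle at the origin, and join $(k,1)$ to $(k+1,0)$ and $(k+2,0)$ for all $k \ge 0$. The loads from this cone are $2$ at $u_{l-1}$, $4$ at $u_l$, and the standard ones elsewhere. In total, the origin has load $n+1 \le 6$, every other point of $\Gamma$ has load at most $6$, and no point outside $\Gamma$ is used.
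\end{proof}

\section{Star-shaped case}
Let $A$ be as in Theorem \ref{list} (c), with central curve $E_0 \cong \mP^1$ and $E_0^2=-b \le -2$. Let the $i$-th branch meet $E_0$ at $P_i$, and let $p_i/q_i$ be its Hirzebruch--Jung continued fraction, read from the center. We order the branches so that $p_1 \le p_2 \le \cdots$, and denote the graph by $(b;q_1/p_1,q_2/p_2,\dots)$. We call $P_i$ a \textit{special} point of type $q_i/p_i$, and the other points of $E_0$ \textit{ordinary}. Choose $P_0 \in E_0$ and put
$$D=bP_0-\sum_i \frac{q_i}{p_i}P_i, \qquad d_n=\deg\lfloor nD \rfloor.$$
Negative definiteness gives $\delta=\deg D>0$. We use the notation of Section 2 for $(E_0,D)$.

\begin{lem}[cf. \cite{Pi}, \cite{ToW}]\label{graded}
The graded ring of the filtration $F_n=H^0(X,\cO_X(-nE_0))$ is $G=\bigoplus H^0(E_0,\cO_{E_0}(\lfloor nD \rfloor))$.
\end{lem}
\begin{proof}
Let $W_n$ be the anti-nef closure of $nE_0$ along the branches, that is, the smallest cycle which has coefficient $n$ at $E_0$ and meets all other components nonpositively. By induction on the length of a branch, each coefficient of $W_n$ is obtained from the preceding one by dividing by the continued fraction of the remaining part of the branch and rounding up. In particular, the first coefficient on the $i$-th branch is $\lceil nq_i/p_i \rceil$, and $\cO_{E_0}(-W_n)=\cO_{E_0}(\lfloor nD \rfloor)$. Since $F_n=H^0(X,\cO_X(-W_n))$, restriction to $E_0$ embeds the graded ring in $G$. If $G_n \ne 0$, then $W_n\cdot E_0=-d_n \le 0$. So $W_n$ is anti-nef, and surjectivity follows from Remark \ref{lift}.
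\end{proof}

\begin{thm}\label{star}
Assume that $K\cdot E \le 4$, and that $K\cdot E \le 3$ in the case $(2,2,2,2)$. Then $A$ is semistable.
\end{thm}
\begin{proof}
\setcounter{cln}{0}
By Theorem \ref{MS}, we may assume that $A$ is not a rational double point. Let $H=\{n \ge 0 \mid d_n \ge 0\}$. This semigroup has the form $\{0,n_0,n_0+1,\dots\}$, and $d_n=-1$ for $0<n<n_0$. To see this, note that $d_1 \ge 0$ unless the graph is $(3;\frac12,\frac12,\frac12,\frac12)$, where $n_0=2$, or there are three branches and $b=2$. In the latter case
$$d_1=-1, \qquad d_2=1-\#\{i \mid q_i/p_i>1/2\}.$$
If $d_2 \ge 0$, then $\sum\lceil 3q_i/p_i \rceil \le 6$ for each of the six triples, so $n_0=2$. If $d_2<0$, then $\delta>0$ leaves only the graphs $E_6$, $E_7$, $E_8$ and
\begin{equation}\label{two}
(2;\tfrac13,\tfrac23,\tfrac23), \qquad (2;\tfrac12,\tfrac23,\tfrac35).
\end{equation}
For these two, $K\cdot E=1$ and $(d_1,\dots,d_5)$ is $(-1,-1,1,0,0)$ and $(-1,-1,0,0,0)$ respectively, so $n_0=3$.

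By Proposition \ref{degen} and Lemma \ref{graded}, we have to prove $e(I) \le 6\ell$ for a homogeneous ideal $I \subset G[t]$ of colength $\ell$. Substituting $t^k$ for $t$ multiplies $e(I)$, $\ell$ and all $r_P$ by $k$. Passing to the integral closure preserves $e(I)$ and the $r_P$, and does not increase $\ell$. Hence we may assume that $I$ is integrally closed and that all $r_P[n,j]$ are integers divisible by $6$. By Proposition \ref{volume} (i), $I_{n,s}$ is then the space of all sections of a subsheaf of $\cO_{\mP^1}(d_n)$, and
\begin{equation}\label{dim}
\dim I_{n,s}=\bigl(d_n+1-\#\{(P,j) \mid r_P[n,j]>s\}\bigr)^+.
\end{equation}
In particular $\rho_n$ is divisible by $6$ for $n \in H$. Let $\rho$ be the piecewise linear interpolation of these values, and put $\rho_n=\rho(n) \in \mZ$ also for $0<n<n_0$. We write
$$\kappa_n=\rho_{n-1}-2\rho_n+\rho_{n+1}, \qquad a_n=(\rho_{n+1}-\rho_n)^+,$$
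and $x_P[n,j]=(r_P[n,j]-\rho_n)^+$ for $n \in H$. As a function of $j$, the last number is convex, nonincreasing and at most $\rho_0$.

\begin{cln}
\begin{enumerate}
\item $\ell=\sum_{n \ge 0}(d_n+1)\rho_n+\sum_{n \in H}\sum_{P,j}x_P[n,j]$. For $n \in H$, at most $d_n$ of the numbers $x_P[n,j]$ are nonzero.
\item Let $n-1,n,n+1 \in H$. There are at least $d_n+1$ pairs $(P,j)$ with $r_P[n,j] \ge \rho_n$. For such a pair, if the midpoint of $[n-1,i]$ and $[n+1,i']$ is not above $[n,j]$, then
$$x_P[n-1,i]+x_P[n+1,i'] \ge -\kappa_n.$$
\item $\rho_{n+n'} \le \rho_n$ for $n,n' \in H$. If $n_0=1$, all $a_n$ vanish. If $n_0=2$, then $\sum_n a_n \le \rho_0$.
\item If $a_n>0$, there are integers $o_P \ge 0$ with $\sum_P o_P=d_n$ such that $x_P[n,j]-x_P[n,j+1] \ge a_n$ for all $j<o_P$.
\end{enumerate}
\end{cln}
\begin{proof}[Proof of Claim $1$]
Assertion (1) follows from \eqref{dim}. For (2), use \eqref{dim} with $s=\rho_n-1$ and the convexity of $r_P$.

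The first two assertions of (3) hold because $I$ is an ideal. Let $n_0=2$ and $\rho_n \le s<\rho_{n+1}$. Then $n \ge 2$, and $n$ is the least degree with $I_{n,s} \ne 0$, since otherwise $I_{n+1,s} \ne 0$. So the intervals $[\rho_n,\rho_{n+1})$ are disjoint in $[0,\rho_0)$.

For (4), we show that $\dim I_{n,s} \ge 2$ implies $I_{n+1,s} \ne 0$. Let $(n,z_P)$ be the lowest lattice point in the column $n$ with $r_P \le s$. Then $\sum z_P \le n\delta-1$. At the lattice points $(n+1,z_P+\nu_P(1))$ we still have $r_P \le s$, and their heights add up to at most $n\delta-1+\delta-d_1 \le (n+1)\delta$. Hence $I_{n+1,s} \ne 0$. It follows that $I_{n,s}$ is the same line for all $\rho_n \le s<\rho_{n+1}$. If $\sum o_PP$ is its divisor, then $x_P[n,o_P]=0$, and $x_P[n,o_P-1] \ge a_n$ when $o_P>0$. Now use convexity in $j$.
\end{proof}

Next we define a unimodular triangulation $T_P^0$ of $\Omega$ for every $P$. The half-strip above $[n,0]$ and $[n+1,0]$ favors the column in which $\nu_P$ is smaller. At an ordinary point it favors the left column, and these half-strips cover $\Omega$. At a special point of type $q/p$, one polygon remains over each interval $[kp,(k+1)p]$. Denote its vertex $[kp+i,0]$ by $i$. We cut it into the triangles
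\begin{align*}
&\{0,i,i+1\} \quad (1 \le i \le p-1) && \text{for type } 1/p,\\
&\{0,1,2\},\ \{2,3,4\},\ \{2,4,5\},\ \{0,2,5\} && \text{for type } 2/5.
\end{align*}
For the types $(p-1)/p$ and $3/5$ we use the mirror images under $i \mapsto p-i$. As $p \le 6$, there are no other types.

Let $\tau_P(n)$ be the number of these additional triangles at $[n,0]$. For a special point $P$ and $n \ge 1$, put
$$\theta_P(n)=2+\nu_P(n-1)-2\nu_P(n)+\nu_P(n+1)-\tau_P(n).$$
The values for $n \ge 1$ are as follows. For the mirror types, replace $n$ by $-n$.
$$
\begin{array}{c|ccc|ccccc}
 & \multicolumn{3}{c|}{\text{type } 1/p} & \multicolumn{5}{c}{\text{type } 2/5}\\
n \bmod p & 0 & 1 & \text{others} & 0&1&2&3&4\\ \hline
\tau_P(n) & p&1&2 & 4&1&4&1&2\\
\theta_P(n) & 3-p&0&0 & -1&0&-1&0&0\\
\text{load of } [n,0] & p+2&5&5 & 6&5&6&5&5
\end{array}
$$
At an ordinary point, $[n,0]$ has load $3$ for $n \ge 1$. At every point, $[n,j]$ has load $6$ for $n,j \ge 1$.

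A load exceeds $6$ only for the types $1/p$ and $(p-1)/p$ with $p=5,6$. We repair this by exchanging diagonals of unimodular parallelograms. For type $1/5$ we make the first of the following exchanges, and for type $1/6$ all three in order, at every positive multiple $N$ of $p$:
\begin{align*}
\{[N,0],[N,1]\} &\longmapsto \{[N-1,0],[N+1,0]\},\\
\{[N,0],[N+1,0]\} &\longmapsto \{[N-1,0],[N+2,0]\},\\
\{[N-1,0],[N-1,1]\} &\longmapsto \{[N-2,0],[N,1]\}.
\end{align*}
For the types $4/5$ and $5/6$ we reflect these in the column $N$. Each exchange lowers the loads on the left by one and raises those on the right by one. Afterwards all loads are at most $6$. For type $1/6$, the vertices $[N-3,0]$, $[N-1,1]$ and $[N+1,0]$ have load $5$.

We also allow one further modification. Suppose that the half-strip between $n$ and $n'=n\pm1$ favors $n$. Its part above $[n,1]$ and $[n',0]$ is again a half-strip. If this part was not touched by the exchanges, we may give it the other triangulation. This lowers the load of $[n,1]$ by one, raises that of $[n',0]$ by one, and changes no other load. We call it the \textit{transfer from $n$ to $n'$}. We will make transfers only where we say so, and only when $[n',0]$ has load $5$.

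Let $T_P$ be the resulting triangulations and $w_P \le 6$ their loads. Put
$$S_n=\sum_{P,j}(6-w_P[n,j])\,x_P[n,j] \ge 0 \qquad (n \in H).$$
Put $\gamma_n=\sum_i\theta_{P_i}(n)$ if there are three branches, and $\gamma_n=2(-1)^n$ if there are four. Finally, let
$$\Phi=
\begin{cases}
\sum_{k \ge 1}\kappa_{5k}^+ & \text{if $P_3$ has type $1/5$ or $4/5$},\\
\sum_{k \ge 1}(\kappa_{6k-1}^++2\kappa_{6k}^++\kappa_{6k+1}^+) & \text{if $p_3=6$},\\
0 & \text{otherwise}.
\end{cases}$$

We now make $\rho$ convex. We have $\rho(m)=\sum_{n \ge 1}\kappa_n(n-m)^+$. Put
$$\varphi(m)=\sum_{n \ge 1}\kappa_n^-(n-m)^+, \qquad \rho'(m)=\rho(m)+\varphi(m)=\sum_{n \ge 1}\kappa_n^+(n-m)^+.$$
Both functions are convex, and linear on $[0,n_0]$. Hence they are the functions $\check\rho$ of the ideals $J^\varphi$ and $I^\varphi$ respectively. Let $r'_P$ be the functions attached to $I^\varphi$. For $0<n<n_0$, put $x_P[n,j]=r'_P[n,j]-\rho'(n) \ge 0$, and let
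$$U=\sum_{0<n<n_0}\sum_{P,j}w_P[n,j]\,x_P[n,j].$$

\begin{cln}
We have
\begin{equation}\label{key}
6\ell-e(I) \ge (4-K\cdot E)\rho_0+\sum_{n \ge 1}\gamma_n\rho_n-\Phi+\sum_{n \in H}S_n-U.
\end{equation}
\end{cln}
\begin{proof}[Proof of Claim $2$]
For a compactly supported function $\psi(m)$ which is linear between consecutive integers, define the linear functional
$$\Lambda(\psi)=6\delta\int_0^\infty m\psi\,dm+6\sum_P\int_\Omega\bigl(\psi^{T_P^0}-\psi\bigr).$$

If $\psi$ is convex, then so is $\psi^{T_P^0}$. Indeed, it equals $\psi$ on the half-strips, so only the interior edges of the additional triangles need to be checked. Let such an edge join the columns $n_1<n_2$, and let the opposite vertices lie in the columns $n_3$ and $n_4$. After subtracting an affine function, we have $\psi(n_1)=\psi(n_2)=0$, and $\psi \ge 0$ outside the open interval $(n_1,n_2)$. As the two triangles have equal area, convexity across the edge means $\psi(n_3)+\psi(n_4) \ge 0$. This is clear if $n_2=n_1+1$. For the other edges in our lists, $(n_3+n_4)/2$ lies outside $(n_1,n_2)$, and the inequality follows from the convexity of $\psi$.

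Consequently the epigraph of $\varphi^{T_P^0}$ contains the Newton polyhedron of $J^\varphi$ at $P$. The equality in Proposition \ref{volume} (ii) gives $e(J^\varphi) \ge \Lambda(\varphi)$.

Let $n \in H$ and $s=\rho_n+x_P[n,j]$. Then $I_{n,s}$ is the space of sections of a globally generated line bundle on $\mP^1$, and it contains an element $g$ such that $(n,\ord_Pg)$ is not above $[n,j]$. Hence $r'_P[n,j] \le \rho'(n)+x_P[n,j]$. This holds for $n \notin H$ by definition. Therefore $r'_P \le (\rho')^{T_P}+x_P^{T_P}$. Passing from $T_P^0$ to $T_P$ changes six times the integral of the interpolation of $\rho'$ by
$$\rho'(N-1)-2\rho'(N)+\rho'(N+1) \quad\text{or}\quad \rho'(N-2)-2\rho'(N)+\rho'(N+2)$$
at each $N$ where exchanges are made, according as $p=5$ or $6$. Transfers do not change it. These changes add up to $\Phi$. By Proposition \ref{volume} and \eqref{load},
$$e(I^\varphi) \le \Lambda(\rho')+\Phi+\sum_{P,v}w_P(v)x_P(v).$$
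Lemma \ref{super} now yields $e(I) \le \Lambda(\rho)+\Phi+\sum_{P,v}w_P(v)x_P(v)$.

It remains to compute $\Lambda$. Over $m$, the total height of the additional polygons is $m\delta$ minus the linear interpolation of the $d_n$. Integrating, we find that the coefficient of $\psi(n)$ in $\Lambda(\psi)$ is
$$d_{n-1}+4d_n+d_{n+1}+\sum_i\tau_{P_i}(n)=6(d_n+1)-\gamma_n$$
for $n \ge 1$. The coefficient of $\psi(0)$ is $d_1+\sum_i\tau_{P_i}(0)$. In each type, $\tau_{P_i}(0)-1$ is the degree of $K$ on the $i$-th branch, so this coefficient is $2+K\cdot E$. Now \eqref{key} follows from Claim 1 (1).
\end{proof}

\begin{cln}
\begin{enumerate}
\item If there are three branches and $n_0 \le 2$, then $U \le S_2$.
\item For $(3;\frac12,\frac12,\frac12,\frac12)$, we have $U \le \frac12S_2+2\rho_0$.
\item For the graphs \eqref{two}, we have $U \le 3\rho_0$ and $U \le \rho_0+2\rho_4$ respectively.
\end{enumerate}
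\end{cln}
\begin{proof}[Proof of Claim $3$]
We may assume that $n_0 \ge 2$. Let $\xi_P(z)$, for $z \ge \nu_P(n_0)$, be the linear interpolation of $x_P$ along the column $n_0$. Convexity of $r'_P$ on the rays from the origin gives
\begin{equation}\label{ray}
x_P(n,z) \le \frac{n}{n_0}\,\xi_P\Bigl(\frac{n_0z}{n}\Bigr)
\end{equation}
for lattice points $(n,z)$ with $0<n<n_0$ and $n_0z/n \ge \nu_P(n_0)$.

Let $n_0=2$. Then \eqref{ray} applies to the whole column $1$. Since $d_2 \le 2$, an ordinary point contributes at most $\frac32x_P[2,0]$ to $U$, which is half of its contribution to $S_2$. With three branches, the special points contribute nothing. Indeed, either $d_2=0$, or $d_2=1$ and $\nu_{P_i}(1) \ge \frac12$ for all $i$, in which case $2\nu_{P_i}(1)=\nu_{P_i}(2)+1$. With four branches, a special point contributes at most $\frac52x_P[2,1]$. This is nonzero for at most one $P$, and $x_P[2,1] \le \frac12x_P[2,0] \le \frac12\rho_0$. This proves (1) and (2).

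For $(2;\frac13,\frac23,\frac23)$ we have $d_3=1$. So only one point $P$ can contribute, and \eqref{ray} gives $x_P(n,z) \le (\frac n3-z)^+\rho_0$. The contribution is at most $3(\frac13+\frac23)\rho_0$ if $P$ is ordinary, and at most $\frac53\rho_0$ if $P$ is special.

For $(2;\frac12,\frac23,\frac35)$ we have $d_3=d_4=0$. By \eqref{ray}, only the vertex $(2,0)$ at $P_1$ contributes, and its load is $4$. It is the midpoint of the lattice points $(0,0)$ and $(4,0)$, so $x_{P_1}(2,0) \le \frac12\kappa_3^+$. Since $\rho_2=\frac13(\rho_0+2\rho_3)$, we have $\kappa_3 \le \frac13\rho_0+\rho_4$, and (3) follows.
\end{proof}

We now show that the right-hand side of \eqref{key} is nonnegative. We use Claim 1 (3) without further mention.

\smallskip
\noindent\textit{The cases $(2,3,3)$, $(2,3,4)$, $(3,3,3)$ and $(2,4,4)$.}
Here $\Phi=0$. In the first three cases $\gamma_n \ge 0$ for all $n$. In the last case $\sum\gamma_n\rho_n=\sum_{k \ge 1}(\rho_{4k-2}-\rho_{4k}) \ge 0$. We conclude by Claim 3.

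\smallskip
\noindent\textit{The case $(2,2,2,2)$.}
The first two terms of \eqref{key} add up to
$$(3-K\cdot E)\rho_0+\sum_{N \text{ odd}}\kappa_N.$$
For even $n$, we have $w_P[n,0] \le 4$ at every $P$. Hence Claim 1 (2) gives $\kappa_N+\frac12(S_{N-1}+S_{N+1}) \ge 0$ for every odd $N \in H$. This suffices if $n_0=1$. If $n_0=2$, then $K\cdot E=1$ and $\kappa_1=0$. The terms $2\rho_0+\frac12S_2$ are left over, and they cover $U$ by Claim 3.

\smallskip
\noindent\textit{The case $(2,3,5)$.}
We have $\sum\gamma_n\rho_n-\Phi=\sum_{k \ge 1}(\rho_{4k-2}+\rho_{4k}-R_k)$, where
$$R_k=
\begin{cases}
\max(2\rho_{5k},\ \rho_{5k-1}+\rho_{5k+1}) & \text{if } q_3=1,4,\\
\rho_{5k-3}+\rho_{5k} & \text{if } q_3=2,\\
\rho_{5k-2}+\rho_{5k} & \text{if } q_3=3.
\end{cases}$$
The summands with $k \ge 3$ are nonnegative, and so is the one with $k=2$ unless $q_3=2$. If $n_0=3$, then by Claim 3 the right-hand side of \eqref{key} is at least
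$$2\rho_0-\rho_4-\rho_5+(\rho_2-\rho_3) \ge 0.$$
If $n_0 \le 2$, the sum is at least $-a_4$, $-a_4-a_6$ and $-a_2-a_4$ in the three cases respectively. This suffices if $n_0=1$ or $K\cdot E \le 3$.

The only remaining graph is $(2;\frac12,\frac13,\frac15)$. Here we make the transfer from $4$ to $3$ at $P_3$. Since $d_4=3$, Claim 1 (4) gives
\begin{equation}\label{transfer}
S_4 \ge \sum_{P \ne P_3}x_P[4,0]+x_{P_3}[4,1] \ge (d_4-1)a_4 \ge a_4,
\end{equation}
as required.

\smallskip
\noindent\textit{The case $(2,3,6)$.}
Here $n_0 \le 2$. We have $\sum\gamma_n\rho_n-\Phi=\sum_N Q_N$, where $N$ runs over the positive multiples of $6$ and
$$Q_N=\rho_{N-4}+\rho_{N-2}-2\rho_N-\kappa_{N-1}^+-2\kappa_N^+-\kappa_{N+1}^+.$$
We first show that
\begin{equation}\label{Q}
Q_N \ge
\begin{cases}
-a_{N-2}-2a_N & \text{if } \kappa_N>0,\\
-a_{N-1}-a_{N+1}-\kappa_N^- & \text{if } \kappa_N \le 0.
\end{cases}
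\end{equation}
To shorten the indices we write the proof for $N=6$; it is the same for every $N$. Put $\sigma_n=\rho_n-\rho_{n+1}$. Then $\kappa_n=\sigma_{n-1}-\sigma_n$, $a_n=\sigma_n^-$, $\sigma_n+\sigma_{n+1} \ge 0$ for $n \ge 2$, and $\rho_2-\rho_4 \ge a_4$. In particular $\kappa_{n+1}^+ \le 2\sigma_n^+$ for $n \ge 2$. If $\kappa_6>0$, then
$$Q_6=(\rho_2-\rho_4)+(2\sigma_4-\kappa_5^+)+(2\sigma_6-\kappa_7^+) \ge a_4-2a_4-2a_6.$$
If $\kappa_6 \le 0$, then $\sigma_6 \ge |\sigma_5| \ge 0$, and
\begin{align*}
Q_6+\kappa_6^-&=(\rho_2-\rho_4)+(\sigma_4+\sigma_5)+\min(\sigma_4,\sigma_5)+\min(\sigma_6,\sigma_7)\\
&\ge a_4-(a_4+a_5)-a_7.
\end{align*}
This proves \eqref{Q}.

If $b=2$, then $\delta>0$ and $K\cdot E \le 4$ leave only $(2;\frac12,\frac13,\frac56)$ and $(2;\frac12,\frac23,\frac16)$. For the first of these, $K\cdot E=1$. We have $\kappa_N^- \le \sigma_N^++a_{N-1}$, and $\sum_N\sigma_N^+ \le \rho_0$ because $\sigma_N^+ \le \rho_N-\rho_{N+6}$. Hence $\sum Q_N \ge -2\sum_n a_n-\rho_0 \ge -3\rho_0$, which suffices.

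From now on, either $b \ge 3$ and all $a_n$ vanish, or the graph is $(2;\frac12,\frac23,\frac16)$. In both cases $d_N \ge 4$. In the second case also $d_{N-2},d_{N-1} \ge 2$ and $d_{N+1} \ge 3$. It is enough to prove that, for each $N$,
$$Q_N+S_{N-2}+S_{N-1}+S_N+S_{N+1} \ge 0.$$

Suppose that $\kappa_N>0$. By \eqref{Q}, we may assume that $b=2$. At $P_3$ we make the transfers from $N-2$ to $N-3$ and from $N$ to $N+1$. As in \eqref{transfer}, we get $S_{N-2} \ge a_{N-2}$ and $S_N \ge 3a_N$, and we are done.

Suppose that $\kappa_N \le 0$. We make no transfer for this $N$, and we show that $S=S_{N-1}+S_{N+1}$ satisfies
\begin{equation}\label{goal}
S \ge a_{N-1}+a_{N+1}+\kappa_N^-.
\end{equation}
Put $(i_P,j_P)=(0,0)$ for $P \ne P_3$. For $P=P_3$, put $(i_P,j_P)=(1,0)$ or $(0,1)$ according as its type is $1/6$ or $5/6$. Let
\begin{align*}
y_P&=x_P[N-1,i_P]+x_P[N+1,j_P],\\
y'_P&=x_P[N-1,i_P+1]+x_P[N+1,j_P+1].
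\end{align*}
The loads computed above and Claim 1 (4) give
$$S \ge \sum_Py_P+2\sum_{P \text{ ordinary}}y_P, \qquad \sum_P(y_P-y'_P) \ge a_{N-1}+a_{N+1}.$$
We apply Claim 1 (2), noting that $\nu_P(N-1)+\nu_P(N+1)=1$ at special points. There are at least five pairs $(P,j)$ with $r_P[N,j] \ge \rho_N$. If one of them has $P$ ordinary, then $y_P \ge \kappa_N^-$. If one of them has $P$ special and $j \ge 2$, then $y'_P \ge \kappa_N^-$. In both cases \eqref{goal} follows.

Otherwise, two different special points occur with $j=1$. Each has $y_P \ge \kappa_N^-$, so $S \ge 2\kappa_N^-$. This proves \eqref{goal} if $b \ge 3$. If $b=2$, then all $j_P$ vanish, and Claim 1 (4) also gives $S \ge a_{N-1}+3a_{N+1}$. Moreover $\kappa_N^- \ge 2a_{N-1}$, because $\rho_{N+1} \le \rho_{N-1}$. Therefore
$$3S \ge 4\kappa_N^-+a_{N-1}+3a_{N+1} \ge 3(\kappa_N^-+a_{N-1}+a_{N+1}).$$
This proves \eqref{goal} and completes the proof of the theorem.
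\end{proof}

\begin{rem}\label{explain}
The function $\rho$ can be read in terms of cycles. If $\bigoplus I_st^s \subset A[t]$ is integrally closed, then its Rees valuations impose on $I_s$ conditions which are linear in $s$. On a suitable resolution, the cycle of $I_s$ is obtained from them by rounding up and taking the anti-nef closure. The least $n \in H$ with $\rho_n \le s$ plays the role of the coefficient of $E_0$ in this closure. The closure can raise this coefficient, and this is why $\rho$ may differ from its convex envelope $\check\rho$. Claim 1 (2) and (4) say that such corrections are accompanied by base points in nearby degrees.
\end{rem}

\section{The classification}
\begin{thm}\label{main}
Let $A$ be a two-dimensional excellent normal local ring with algebraically closed residue field. Then $A$ is semistable if and only if $A$ is log canonical and either $e(A) \le 5$, or $e(A)=6$ and $A$ is not of type $\widetilde{D}$.
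\end{thm}
\begin{proof}
We begin with a computation for type $\widetilde{D}$. Let $E_1,\dots,E_r$, $r \ge 1$, be the chain, put $b_i=-E_i^2$ and $d=K\cdot E=\sum(b_i-2) \ge 1$. The cycle $Z=E+\sum_{i=1}^r E_i$ is anti-nef, with $Z^2=-4d$ and $K\cdot Z=2d$. If $d=1$, then $e(A) \le 2+K\cdot Z=4$. If $d \ge 2$, let $i$ and $j$ be the first and the last index $k$ with $b_k \ge 3$. Then $E+\sum_{k<i}E_k+\sum_{k>j}E_k$ is anti-nef, and $K$ has degree $d$ on it. By Remark \ref{lift}, $e(A)=d+2$. Thus $e(A) \le 5$ if and only if $d \le 3$.

Suppose that $A$ is semistable. It is log canonical by Theorem \ref{MS}, and the ideal $(\m,t)$ shows that $e(A) \le 6$. If $A$ is of type $\widetilde{D}$, consider
$$I=(\mathfrak{a}_Z,\ \m t,\ t^2).$$
Since $2Z_f \ge Z$, we have $\m^2 \subseteq \mathfrak{a}_Z$, so $(\mathfrak{a}_Z,t^2)$ is a reduction of $I$. By Theorem \ref{anti-nef}, $e(I)=8d$ and $\ell(A[[t]]/I)=d+1$. Hence $8d \le 6(d+1)$, that is, $d \le 3$.

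Conversely, suppose that $A$ satisfies the stated conditions. By Theorem \ref{MS}, we may assume that $A$ is not regular. In case (a) of Theorem \ref{list}, apply Proposition \ref{elliptic}. In cases (b) and (c), we have $K\cdot E \le e(A)-2$ by Remark \ref{lift}, so Proposition \ref{chain} and Theorem \ref{star} apply.
\end{proof}

\begin{expl}
$(1)$ The simple elliptic hypersurface singularities $\widetilde{E}_6$, $\widetilde{E}_7$ and $\widetilde{E}_8$ have multiplicity at most three, so they are semistable for every value of the modulus. Together with \cite[Theorem 7.5.1]{MS}, this shows that all two-dimensional complex semi-log canonical hypersurface singularities are semistable. Theorem \ref{main} also answers, for normal surfaces, the question of Ma and Smirnov on multiplicity at most $\dim A+1$.

$(2)$ A quotient singularity $\mC^2/\Gamma$, with $\Gamma \subset GL_2(\mC)$ finite, is semistable if and only if its multiplicity is at most six.

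$(3)$ The graphs $(3;\frac13,\frac13,\frac13)$ and $(6;\frac12,\frac12,\frac12,\frac12)$ both give rational log canonical singularities of multiplicity six. The second is not semistable: the ideal in the above proof has multiplicity $32$ and colength $5$. The first is semistable, and the inequality is sharp for infinitely many ideals of its graded ring. Indeed, $K\cdot E=4$ and all $\gamma_n$ vanish, so $e(J^\varphi)=6\,\ell(G[t]/J^\varphi)$ for every convex $\varphi$. For instance, $\varphi(n)=(3-n)^+$ gives multiplicity $54$ and colength $9$.
\end{expl}

The lists of Mumford and Shah also contain non-normal singularities, which we have not treated. Proposition \ref{chain} suggests that pinch points lower the admissible multiplicity.

\begin{ques}
Which non-normal two-dimensional Cohen--Macaulay local rings are semistable?
\end{ques}

\end{document}
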